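\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\link}{\operatorname{link}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\col}{\operatorname{col}}

\begin{document}

\title{Wreath Products and Simplicial Spheres of Superpolynomial Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct PL spheres with $n$ vertices whose dual graphs have diameter at least $n^{c\log\log\log n}$, for an absolute constant $c>0$. Hence the polynomial Hirsch conjecture is false for simplicial spheres. The spheres are assembled from wreath products, following a long sequence of simplicial complexes whose common faces have contractible links.
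\end{abstract}

\maketitle

\section{Introduction}

Walkup \cite{Walkup} showed in 1978 that triangulated spheres can violate the Hirsch bound, and Mani and Walkup \cite{ManiWalkup} did the same in dimension $11$. The bound in question is $n-d$ for the \emph{diameter} of a $(d-1)$-sphere with $n$ vertices, that is, for the diameter of the graph in which two facets are adjacent if they have a common ridge. Polytopal examples were found much later by Santos \cite{Santos12}. All these spheres exceed the bound by a small constant factor only. The best published lower bound that we know of is about $1.11(n-d)$, due to Criado and Santos \cite{CriadoSantos}; see also the recent account by Benedetti and Menara \cite{BenedettiMenara}. The upper bounds are far away: $O(2^dn)$ by Larman \cite{Larman} and $n^{O(\log d)}$ by Kalai and Kleitman \cite{KalaiKleitman}.

The polynomial Hirsch conjecture asserts that the diameter is bounded by a polynomial in $n$ and $d$. It originates from linear programming, where it concerns polytopes. But the proofs of the upper bounds do not need convexity, and the conjecture has also been made for spheres \cite{CriadoSantos} and for normal complexes \cite{BenedettiMenara}. A conjecture of H\"ahnle from the Polymath~3 project would even give the bound $d(n-1)$ for all triangulated manifolds; see Santos \cite{Santos13}. Superlinear diameters have been obtained for more general objects. The connected layer families of Eisenbrand, H\"ahnle, Razborov, and Rothvo\ss{} \cite{EHRR} can have length $\Omega(n^2/\log n)$, and pure complexes with disconnected links can have exponential diameter \cite{Santos13}.

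We prove that there is no polynomial bound for spheres. For all large $n$, Theorem~\ref{thm:main} provides a PL sphere with $n$ vertices and diameter at least $n^{c\log\log\log n}$. The conjecture for polytopes remains open, but a proof of it has to use a property which polytopes do not share with all PL spheres.

One-point suspensions already enter the example of Mani and Walkup. Their iterates, the reduced joins and wreath products of Joswig and Lutz \cite{JoswigLutz}, are what allows us to use vertices many times. In a wreath product, each vertex of a sphere $\Sigma$ is replaced by $w$ copies, and a face is tied to a particular region of $\Sigma$ only if it contains all copies of some vertex. We chain together $D$ spheres derived from this wreath product on a common set of vertices. This multiplies the distance between two distinguished vertex stars by $D$, while the number of vertices grows, up to an additive constant, by a factor of only $D^{o(1)}$.

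The difficulty is that a face which occurs in two members of the chain has to occur in all members in between, and its link has to be a sphere. Section~\ref{sec:comb} solves the first problem in a purely combinatorial setting. Section~\ref{sec:contr} makes the links of the common faces contractible. In Section~\ref{sec:pl} we thicken contractible complexes to balls, and Section~\ref{sec:spheres} assembles the spheres.

\section{The Combinatorial Constructions}\label{sec:comb}

All complexes are finite simplicial complexes and contain the empty face. Not every element of the ground set needs to be a vertex. For $Z\subseteq V\times U$, the \emph{fiber} over $v\in V$ is $Z_v=\{u:(v,u)\in Z\}$, and the \emph{support} is $\supp Z=\{v:Z_v\neq\emptyset\}$. We write $S+v$ for $S\cup\{v\}$ and $[k]$ for $\{1,\dots,k\}$.

\subsection{Layerings and Hosts}

\begin{defn}
A sequence $K_1,\dots,K_T$ of complexes on a ground set $V$, with $T\ge2$, is \emph{convex} if $K_r\cap K_u\subseteq K_t$ whenever $r<t<u$. A face is \emph{shared} if it belongs to $K_t$ for at least two values of $t$. A convex sequence is a \emph{layering} if no shared face is a maximal face of any \emph{layer} $K_t$. Its \emph{length} is $T$, its \emph{size} is $|V|$, and its \emph{rank} is the largest cardinality of a face. It is \emph{partite} if $V$ is divided into \emph{parts} such that each face meets each part at most once.
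\end{defn}

Layerings are a non-pure version of the connected layer families of \cite{EHRR}. The empty face is shared, so each layer has a vertex. A layering can be shortened by omitting layers at the end. Layers which are indexed by pairs are ordered lexicographically, and those with the same first index form a \emph{block}.

\begin{exmp}\label{ex:trivial}
The complexes $K_t=\{\emptyset,\{t\}\}$ form a partite layering with a single part.
\end{exmp}

\begin{defn}
A layering is \emph{hosted} if it comes with subcomplexes $N_t\subseteq K_t$ and with a vertex $h(S)\in S$, the \emph{host}, for each $S\in K_t\setminus N_t$, such that
\begin{itemize}
\item[(H1)] every shared face of $K_t$ lies in $N_t$;
\item[(H2)] $h(S)=h(S')$ if $S\subseteq S'$ both lie in $K_t\setminus N_t$;
\item[(H3)] every $E\in N_t$ is contained in some $S\in K_t\setminus N_t$ with $h(S)\notin E$.
\end{itemize}
\end{defn}

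Several times we use graphs of polynomials as sets with small pairwise intersections, a standard device; cf.\ Erd\H{o}s, Frankl, and F\"uredi \cite{EFF}.

\begin{prop}\label{prop:host}
Let $(K_t)$ be a layering of length $T$ on $V$. There are a set $G$ with $|G|=O(\log^2T)$ and a hosted layering $(K_t')$ of length $T$ on $V\times G$ such that $\supp Z\in K_t$ for all $Z\in K_t'$.
\end{prop}

\begin{proof}
Let $s=\lceil\log_2T\rceil$, take a prime $q$ with $2s+1\le q\le 4s+2$, and let $G=\FF_q^2$. Restrict $T$ distinct polynomials of degree at most $s$ to $2s+1$ fixed points. Their graphs $B_1,\dots,B_T$ satisfy $|B_t|=2s+1$ and $|B_t\cap B_u|\le s$ for $t\ne u$. By Hall's theorem there is a bijection $\beta_t$ from the $s$-subsets to the $(s+1)$-subsets of $B_t$ with $A\subset\beta_t(A)$.

Let $K_t'$ be generated by the sets $Z$ such that $\supp Z\in K_t$, one fiber is an $(s+1)$-subset of $B_t$, and all other fibers have at most $s$ elements. Let $N_t$ consist of the faces of $K'_t$ all of whose fibers have at most $s$ elements. Any other face $Z$ has a unique large fiber $Z_v=\beta_t(A)$, and we let $h(Z)$ be the element of this fiber outside $A$. Then (H2) is clear. For (H3), take a generator containing $E$, with large fiber over $v$. Choose an $s$-set $A$ with $E_v\subseteq A\subseteq B_t$, and replace the large fiber by $\beta_t(A)$.

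Let $Z\in K_r'\cap K_u'$ with $r<u$. Since $|B_r\cap B_u|\le s$, it has no large fiber, which gives (H1). Its support is shared. So for $r<t<u$ there is a $v\notin\supp Z$ with $\supp Z+v\in K_t$, and adding a large fiber over $v$ shows that $Z\in K'_t$. Finally, shared faces are not maximal by (H1) and (H3).
\end{proof}

A second layering can be substituted for the hosts.

\begin{prop}\label{prop:subst}
Let $(K_t)$ be a hosted layering of length $T$ on $V$, and let $\cG$ be a complex on $U$. For each $t$, let $(L_{t,\tau})_\tau$ be a layering of length $T'$ on $U$. Suppose that every face which occurs for two values of $t$ belongs to $\cG$. Let $M_{t,\tau}$ consist of all $Z\subseteq V\times U$ for which there is an $S\in K_t\setminus N_t$ with
\[\supp Z\subseteq S,\qquad Z_{h(S)}\in L_{t,\tau},\qquad Z_v\in\cG\ \text{ for all }v\ne h(S).\]
Then $(M_{t,\tau})$ is a layering of length $TT'$.
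\end{prop}

\begin{proof}
Call $Z$ \emph{idle at $t$} if all its fibers lie in $\cG$ and $\supp Z\in N_t$. By (H3), such a set is a non-maximal face of every layer in block $t$.

Suppose that $Z\in M_{t,\tau}$ is not idle at $t$. Then $v=h(S)$ does not depend on the choice of $S$, and $Z$ occurs in no other block. Indeed, if some fiber is not in $\cG$, then it has to lie over the host, and it occurs for only one $t$. Otherwise $\supp Z\notin N_t$, so that $v=h(\supp Z)$, and $\supp Z$ is not shared. Hence $Z$ lies precisely in the layers $M_{t,\tau'}$ with $Z_v\in L_{t,\tau'}$. These are consecutive, and if there are at least two, then $Z_v$ can be enlarged in each of them.

A set which occurs in two blocks $r<u$ is therefore idle at $r$ and at $u$. Its support is shared, so it is idle at every $t$ in between.
\end{proof}

\subsection{Partite Layerings}

We say that a layering has \emph{type $(p,T)$} if it has length $T$ and is partite with at most $p$ parts, each with at most $p$ elements. Such a layering can be lengthened by a factor of $p$ at almost no cost in size. The counter and the random coloring in the following proof are adapted from the nearly quadratic construction of \cite{EHRR}.

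\begin{prop}\label{prop:counter}
For large $p$, a layering of type $(p,T)$ yields a layering of length $(p+1)T$ and size $O(p^2\log p)$.
\end{prop}

\begin{proof}
Take disjoint sets $A$ and $B$ with $\lceil4p\log p\rceil+p$ elements each. There is a coloring $\chi$ of the $p$-subsets of $A\cup B$ by $[p]$ such that, for each $(p-1)$-subset $R$ and each $C\in\{A,B\}$, all colors occur among the sets $R+c$ with $c\in C\setminus R$. Indeed, for a random coloring a pair $(R,C)$ fails with probability at most $p(1-1/p)^{4p\log p}\le p^{-3}$. This event is independent of all but $O(p^2\log p)$ of the others, so the Lov\'asz Local Lemma \cite[Ch.~5]{AlonSpencer} applies.

Let the given layering $(K_\tau)$ have the parts $\{i\}\times[p]$. For $Z\subseteq[p]\times(A\cup B)$ put $\sigma(Z)=\{(i,\chi(Z_i)):|Z_i|=p\}$. For $0\le j\le p$, let layer $(j,\tau)$ consist of all $Z$ with
\[\sigma(Z)\in K_\tau,\qquad |Z_i\cap A|\le j,\qquad|Z_i\cap B|\le p-j\quad\text{ for all }i.\]
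If $\sigma(Z)=\emptyset$, the layers containing $Z$ form consecutive full blocks. Otherwise $Z$ determines $j$, and the admissible $\tau$ form an interval. So the sequence is convex.

If $Z$ is a shared face in layer $(j,\tau)$, then $\sigma(Z)$ is shared. Hence $\sigma(Z)+(i,y)\in K_\tau$ for some new vertex $(i,y)$, and $|Z_i|<p$ because $(K_\tau)$ is partite. Enlarge $Z_i$ within the two bounds until it has $p$ elements, choosing the last one so that the color is $y$.
\end{proof}

Conversely, every layering can be made partite. This is an application of the matching argument of Feldman, Friedman, and Pippenger \cite{FFP}, which we reproduce.

\begin{prop}\label{prop:partite}
A layering of size $n$ and rank $d$ yields a partite layering of the same length with $8d$ parts and size $O(n\log n)$.
\end{prop}

\begin{proof}
Join each element of the ground set $V$ to $k$ independent random elements of $[8d]$. The probability that some set $X\subseteq V$ with $|X|\le 2d$ has fewer than $2|X|$ neighbors is at most $\sum_{x\ge1}(n(8d)^22^{-k})^x$. So for some $k=O(\log n)$ there is a bipartite graph without such a set.

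For a matching $M$ in this graph with $|M|\le d$, let $\delta(X)$ be the number of unmatched neighbors of $X$ minus the number of unmatched elements of $X$. Call $M$ \emph{safe} if $\delta(X)\ge0$ whenever $|X|\le2d$. The empty matching is safe. Removing an edge does not decrease $\delta$, so subsets of safe matchings are safe.

Let $M$ be safe with $|M|<d$, and let $v\in V$ be unmatched. Call $X$ \emph{tight} if $|X|\le2d$ and $\delta(X)=0$. As $\delta(X)\ge|X|-d$ for $|X|\le 2d$, tight sets have at most $d$ elements. As $\delta$ is submodular, the union of two tight sets is tight. So there is a largest tight set $X_0$ avoiding $v$. Since $\delta(X_0+v)\ge0$, some unmatched neighbor $u$ of $v$ is not a neighbor of $X_0$. Adding the edge $vu$ lowers $\delta(X)$, by one, only if $v\notin X$ and $u$ is a neighbor of $X$. Such an $X$ is not tight, so $M+vu$ is safe.

The new ground set is the set of edges, divided into parts by their endpoints in $[8d]$. The new layer $t$ consists of the safe matchings whose endpoints in $V$ form a face of $K_t$. Convexity is inherited, and shared faces extend by the previous paragraph.
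\end{proof}

\subsection{Layerings of Superpolynomial Length}

Proposition~\ref{prop:counter} increases the rank, so it cannot simply be iterated. We restore the rank by a substitution in which the faces of $\cG$ are much smaller than the rank of the substituted layerings. The notation $\tilde O$ hides a factor $(\log p)^{O(1)}$.

\begin{prop}\label{prop:cube}
Let $p$ be a large prime and $T\le\exp(\log^2p)$. A layering of type $(p,T)$ yields one of type $(p',pT^3)$, where $p'$ is a prime with $p^3\le p'=\tilde O(p^3)$.
\end{prop}

\begin{proof}
Let $\cX$ be the given layering, with parts $\{i\}\times\FF_p$ for $i\in\FF_p$. Make $\cX$ hosted by Proposition~\ref{prop:host}. Then substitute $\cX$ itself for every $t$, where $\cG$ consists of all sets which meet each part at most once. This gives a layering $\cY$ of length $T^2$ on the tuples
\[(i,x,g,j,y)\in\FF_p^2\times G\times\FF_p^2,\qquad |G|=\tilde O(1).\]
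Within one face of $\cY$, the entry $x$ is determined by $i$, and $y$ is determined by $(i,g,j)$. Thus $\cY$ has rank at most $p^2|G|$.

Let $s=\lceil\log_2((p+1)T)\rceil=\tilde O(1)$. Choose distinct polynomials $f_t$, for $t\in[(p+1)T]$, over $\FF_p$ of degree at most $s$ and without constant term. Let $\cY_t$ be the image of $\cY$ under the permutation
\[(i,x,g,j,y)\longmapsto(i,x+f_t(j),g,j,y).\]
Consider a face which occurs in both $\cY_t$ and $\cY_u$, where $t\ne u$. On its vertices with a given first entry $i$, both $x-f_t(j)$ and $x-f_u(j)$ are constant. So $(f_t-f_u)(j)$ is constant there, which leaves at most $s$ values for $j$. Hence the face has at most $ps|G|$ vertices.

Next apply Propositions~\ref{prop:counter} and~\ref{prop:host} to $\cX$. We get a hosted layering of length $(p+1)T$ and size $m=\tilde O(p^2)$. Substitute the layerings $\cY_t$ into it, where now $\cG$ consists of all sets with at most $ps|G|$ elements. The result has length $(p+1)T^3$, size $mp^4|G|=\tilde O(p^6)$, and rank at most
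\[p^2|G|+m\cdot ps|G|=\tilde O(p^3).\]
Proposition~\ref{prop:partite} makes it partite with $d'=\tilde O(p^3)$ parts and size $n'=\tilde O(p^6)$. Let $p'$ be the least prime with $p'\ge\max\{p^3,2d',\sqrt{2n'}\}$. Cutting the parts into pieces with at most $p'$ elements leaves at most $d'+n'/p'\le p'$ parts. Finally, shorten the layering to length $pT^3$.
\end{proof}

\begin{cor}\label{cor:long}
For every positive integer $\kappa$ there is a hosted layering whose size $m$ and length $T$ satisfy
\[m^{3\kappa}\le T\le\exp(\exp(O(\kappa))).\]
\end{cor}

\begin{proof}
Fix a large prime $p_0$. Start with Example~\ref{ex:trivial}, of type $(p_0,p_0)$, and iterate Proposition~\ref{prop:cube} to obtain types $(p_k,T_k)$. Put $\alpha_k=\log T_k/\log p_k$. Then $p_k^3\le p_{k+1}\le p_k^4$ and
\[\Bigl(\alpha_k+\frac13\Bigr)\Bigl(1-O\Bigl(\frac{\log\log p_k}{\log p_k}\Bigr)\Bigr)\le\alpha_{k+1}\le\alpha_k+\frac13.\]
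The upper bound gives $\alpha_k\le1+k/3\le\log\log p_k$, so the proposition remains applicable. The lower bound then gives $\alpha_{k+1}\ge\alpha_k+1/4$. For $k=36\kappa$ we have $T_k\ge p_k^{9\kappa}$ and $\log T_k\le\alpha_k4^k\log p_0$. Proposition~\ref{prop:host} yields a hosted layering of length $T_k$ and size at most $p_k^3$.
\end{proof}

\section{Layerings with Contractible Links}\label{sec:contr}

\begin{defn}
A convex sequence is a \emph{contractible layering} if every shared face has a contractible link in every layer which contains it.
\end{defn}

Since $\{\emptyset\}$ is not contractible, this is indeed a layering. Example~\ref{ex:trivial} is contractible. We often use that a join is contractible if one of its factors is, as well as the following criterion.

\begin{prop}\label{prop:classes}
Suppose that the faces of a complex are partitioned into classes $\{E\cup H:H\in C_E\}$, indexed by certain sets $E$, where $C_E$ is a contractible complex with no vertex in $E$. Suppose that every subset of a face in class $E$ lies in a class $E'\subseteq E$. Then the complex is contractible.
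\end{prop}

\begin{proof}
Add the classes in the order of increasing $|E|$. The first one is $C_\emptyset$. Each further step attaches the contractible complex $E*C_E$ along its contractible subcomplex $\partial E*C_E$.
\end{proof}

\subsection{Registers}

We now turn a hosted layering into a family of complexes which can take the place of one part of a partite layering.

\begin{prop}\label{prop:register}
Let $(K_t)$ be a hosted layering of length $T$ on a set $V$ of size $m$. Put $U=V\times[m+2]$ and $R=2(T|U|)^3$. There are complexes $P_t\subseteq P_{t,x}$ on $U\times\ZZ_R$, for $t\in[T]$ and $x\in\ZZ_R$, whose faces meet each set $\{u\}\times\ZZ_R$ at most once, such that
\begin{itemize}
\item[(R1)] the sequence $(P_t)$ is convex;
\item[(R2)] a face in $P_{t,x}\setminus P_t$ lies in no $P_{t',x'}$ with $(t',x')\ne(t,x)$;
\item[(R3)] every face of $P_t$ has a contractible link in $P_{t,x}$.
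\end{itemize}
\end{prop}

\begin{proof}
For a function $f:[T]\times U\to\ZZ_R$ consider the \emph{lines}
\[\ell_{t,x}=\{(u,x+f(t,u)):u\in U\}.\]
Distinct lines with the same $t$ are disjoint. Two lines with two common points, or three lines which form a triangle, require a relation
\[\sum_{i\in\ZZ_k}\bigl(f(t_i,u_i)-f(t_i,u_{i+1})\bigr)=0,\qquad k\in\{2,3\},\]
with distinct $t_i$ and distinct $u_i$. There are fewer than $R$ such relations, and for a random $f$ each holds with probability $1/R$. Fix an $f$ for which none holds. Then two points lie on at most one line, and a point outside a line is collinear with at most one of its points.

Call a set of points \emph{scattered} if no two of them are collinear or lie over the same element of $V$. Supports are taken in $V$. Let $P_t$ consist of the scattered sets with support in $N_t$. Then (R1) follows from (H1).

Fix $\ell=\ell_{t,x}$. Call a scattered set \emph{admissible} if it lies in $P_t$, or if its support $S$ lies in $K_t\setminus N_t$ and its point over $h(S)$ lies on $\ell$. By (H2), subsets of admissible sets are admissible. For $E\in P_t$ disjoint from $\ell$ let
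\[H(E)=\{z\in\ell:E+z\text{ is admissible}\}.\]
We claim that $|H(E)|\ge2$. By (H3) there is an $S\supseteq\supp E$ with $h(S)\notin\supp E$. The line $\ell$ has $m+2$ points over $h(S)$. At most $|E|\le m$ of them are collinear with a point of $E$, and the others belong to $H(E)$. Now define
\[P_{t,x}=\{E\cup H:\ E\in P_t,\ E\cap\ell=\emptyset,\ H\subseteq H(E)\}.\]
This is a complex, since $H(E)\subseteq H(E')$ for $E'\subseteq E$. It contains $P_t$, since a scattered set has at most one point on $\ell$.

If $|H|\ge2$, then the collinear pairs in $E\cup H$ are exactly the pairs in $H$, so the face determines $\ell$. If $|H|\le1$, then the face is admissible. In this case, if it is not in $P_t$, its support determines $t$ by (H1), and its point over the host determines $x$. This proves (R2).

Let $S\in P_t$, and classify the faces $E\cup H\supseteq S$ according to $E$. In the link of $S$, a class consists of the unions of $E\setminus S$ with the subsets of $H(E)\setminus S$. The latter set is non-empty because $|S\cap\ell|\le1$. So (R3) follows from Proposition~\ref{prop:classes}.
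\end{proof}

\begin{prop}\label{prop:compose}
With the same notation, a contractible partite layering of length $T'$ with $d$ parts of cardinality $R$ yields one of length $TT'$ with $d|U|$ parts of cardinality $R$.
\end{prop}

\begin{proof}
Let $(L_\tau)$ be the given layering, with parts $\{i\}\times\ZZ_R$. Consider sets $Z\subseteq[d]\times(U\times\ZZ_R)$ whose fibers $Z_i$ all lie in $\bigcup_xP_{t,x}$, and put
\[\sigma_t(Z)=\{(i,x):Z_i\in P_{t,x}\setminus P_t\}.\]
Let layer $(t,\tau)$ consist of those $Z$ with $\sigma_t(Z)\in L_\tau$. By (R2), the map $\sigma_t$ preserves inclusions, so this is a complex. If $Z$ occurs in two blocks $r<u$, then all its fibers lie in $P_r\cap P_u$, and by (R1) it lies in all layers of the blocks $r,\dots,u$. Convexity within a block is inherited from $(L_\tau)$.

Let $Z$ be a shared face in layer $(t,\tau)$. Then $\sigma=\sigma_t(Z)$ is shared, so $L=\link_{L_\tau}(\sigma)$ is contractible. For $\rho\in L$, let $Y_\rho$ be the join over all $i$ of the links of $Z_i$, taken in $P_{t,x}$ if $(i,x)\in\sigma\cup\rho$, and in $P_t$ if $\sigma\cup\rho$ misses part $i$. The link of $Z$ is $\bigcup_{\rho\in L}Y_\rho$. We have $Y_\rho\cap Y_{\rho'}=Y_{\rho\cap\rho'}$ by (R2), and $Y_\rho$ is contractible for $\rho\ne\emptyset$ by (R3).

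By induction on $|\rho|$, the identity of $Y_\emptyset$ extends to a map $Y_\emptyset*L\to\bigcup Y_\rho$ which sends each $Y_\emptyset*\rho$ into $Y_\rho$. It is a homotopy equivalence on each of these pieces, and hence on their union; see \cite[\S4.G]{Hatcher}. As $Y_\emptyset*L$ is contractible, so is the link of $Z$.
\end{proof}

\begin{cor}\label{cor:contr}
For every $\kappa\ge4$ there are a number $T$ with $2^\kappa\le T\le\exp(\exp(O(\kappa)))$ and a contractible layering of size at most $T^5$ and length at least $T^\kappa$.
\end{cor}

\begin{proof}
Take the hosted layering of Corollary~\ref{cor:long}. Then $|U|\le m^3$, so $|U|^\kappa\le T$ and $R\le T^4$. Start with Example~\ref{ex:trivial} of length $R$, and apply Proposition~\ref{prop:compose} $\kappa$ times.
\end{proof}

\subsection{Colored Complexes}

Next we combine the layers into a single complex. Its vertices are colored, and a face may contain several vertices of the same color.

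\begin{prop}\label{prop:colored}
A contractible layering of size $n$ and length $2D$, with $D\ge2$, yields a complex $\Lambda$ with vertex colors $0,1,\dots,w$, for some $w\ge2$, such that
\begin{itemize}
\item[(C1)] the vertices $\theta_0,\dots,\theta_D$ of color $0$ induce the path with edges $e_r=\{\theta_{r-1},\theta_r\}$;
\item[(C2)] there are $O(n^3\log^2D)$ other vertices;
\item[(C3)] every face which misses a color has a contractible link;
\item[(C4)] if $S$ has all the colors $1,\dots,w$, then $S\cup e_r\in\Lambda$ for at most one $r$.
\end{itemize}
\end{prop}

\begin{proof}
Let $(K_t)$ be the layering, on the ground set $V$. Put $s=\lceil\log_22D\rceil$, and take a prime $w$ with $2sn<w\le4sn$. Let $B_1,\dots,B_{2D}\subseteq\FF_w^2$ be the graphs of distinct polynomials of degree at most $s$. Color $V\times\FF_w^2$ by the first coordinate of $\FF_w^2$, using the colors $1,\dots,w$.

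Fix $t$. Call a fiber $Z_v$ \emph{foreign} if $Z_v\not\subseteq B_t$. Let $L_t$ consist of all $Z\subseteq V\times\FF_w^2$ such that $\supp Z\in K_t$, each foreign fiber has at most $s$ elements, and the set of those $v$ whose fiber is foreign is a shared face of the given layering. This is a complex. If $Z\in L_r\cap L_u$ with $r<u$, then its support is shared and all its fibers have at most $s$ elements. Hence $(L_t)$ is convex, and its shared faces have at most $sn$ vertices.

We claim that a face $S\in L_t$ which misses a color has a contractible link in $L_t$. Classify the faces $Z\supseteq S$ by the subset $E\subseteq Z$ made up of the foreign fibers, and put $\Phi=\supp E$. In the link, this class consists of the sets $(E\setminus S)\cup H$, where $H$ ranges over
\[\{H\subseteq((V\setminus\Phi)\times B_t)\setminus S:\ \Phi\cup\supp S\cup\supp H\in K_t\}.\]
If there is a $v\in\supp S\setminus\Phi$, this complex is a cone, whose apex is the point of $\{v\}\times B_t$ with the missing color. Otherwise it arises from $\link_{K_t}(\Phi)$ by replacing each vertex by a simplex, and it is contractible because $\Phi$ is shared. Proposition~\ref{prop:classes} proves the claim.

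Now take two disjoint copies of $V\times\FF_w^2$. Place $L_t$ on the first copy if $t$ is odd and on the second if $t$ is even. With the simplices $\Theta_{2r-1}=e_r$ and $\Theta_{2r}=\{\theta_r\}$, let
\[\Lambda_t=\Theta_t*L_t*L_{t+1},\qquad\Lambda=\Lambda_1\cup\dots\cup\Lambda_{2D-1}.\]
Properties (C1) and (C2) are clear. The link of $e_r$ is $L_{2r-1}*L_{2r}$. A face in two of these links has at most $2sn<w$ vertices, which gives (C4).

The sequence $(\Lambda_t)$ is convex, as it is convex on each of the three ground sets, and
\[\Lambda_t\cap\Lambda_{t+1}=(\Theta_t\cap\Theta_{t+1})*L_{t+1}*(L_t\cap L_{t+2}).\]
Let $S\in\Lambda$ miss a color. Its links in those $\Lambda_t$ and $\Lambda_t\cap\Lambda_{t+1}$ which contain it are contractible. For if $S$ misses color $0$, they are cones, and otherwise the claim applies to the factor $L_{t+1}$. Adding the $\Lambda_t$ one at a time, we obtain (C3).
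\end{proof}

\section{PL-Topology of Fiber Products}\label{sec:pl}

We use regular neighborhoods and dual cells as in Rourke and Sanderson \cite{RourkeSanderson}, and three further standard facts. Deleting a vertex from a PL sphere leaves a PL ball bounded by the link of that vertex (Newman's theorem). A compact contractible PL manifold of dimension at least $6$ with simply connected boundary is a PL ball (by the $h$-cobordism theorem). A finite regular cell complex whose cells are PL balls is PL homeomorphic to the order complex of its face poset.

\subsection{Ball Models}

In this section some vertices of a complex are colored and others are not. The set of colors which occur in a face $F$ is denoted by $\col F$.

\begin{defn}
A \emph{model} of a complex $\Gamma$ consists of a space $X$ and closed subsets $X_v$, one for each vertex, such that the sets $X_F=\bigcap_{v\in F}X_v$, with $X_\emptyset=X$, satisfy the following.
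\begin{itemize}
\item[(M1)] $X_F$ is a PL ball if $F\in\Gamma$, and it is empty otherwise. All of these are subpolyhedra of $X$.
\item[(M2)] $\partial X_F$ is the union of the $X_{F'}$ with $F'\supsetneq F$ and $\col F'=\col F$.
\item[(M3)] For each set $I$ of colors, the interiors of the balls $X_F$ with $\col F=I$ partition $X$.
\end{itemize}
\end{defn}

\begin{rem}\label{rem:model}
If $\col F\subseteq\col F'$ and $X_F$ meets the interior of $X_{F'}$, then $F\subseteq F'$, by (M2) applied to $F\cup F'$. In particular, let $\Theta$ be a non-empty face all of whose vertices have color $0$. Then the balls $X_{\Theta\cup F}$ form a model of $\link_\Gamma(\Theta)$, if color $0$ is dropped and its remaining vertices are regarded as uncolored.
\end{rem}

\begin{prop}\label{prop:thicken}
Let $\Lambda$ be a complex with $\nu\ge2$ vertices, all of them colored, in which every face that misses a color has a contractible link. Then there is a complex $\Gamma$ with a model whose colored vertices induce $\Lambda$ and which has at most $\nu^{O(\nu)}$ uncolored vertices.
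\end{prop}

\begin{proof}
Call a face \emph{full} if it has all colors. For $S\in\Lambda$, the poset of full faces containing $S$ is contractible. This is clear if $S$ is full. Otherwise start with the contractible poset of all faces which properly contain $S$, and remove those which are not full in the order of increasing cardinality. When a face is removed, the elements above it form the face poset of its link, which is contractible. So the homotopy type never changes.

Let $\mathbb{A}_0\subseteq\RR^\nu$ be the affine space in which the coordinates of each color sum to $1$, and let $\mathbb{A}=\mathbb{A}_0\times\RR^6$. Let $Y\subseteq\mathbb{A}_0\times\{0\}$ consist of the non-negative points whose support is a face of $\Lambda$. This is a complex of products of simplices, one for each full face. For a set $S$ of vertices, let $\Omega_S\subseteq\mathbb{A}$ be the polyhedral cone in which each coordinate indexed by $S$ is maximal among the coordinates of its color. Its relative boundary is the union of the $\Omega_{S'}$ with $S'\supsetneq S$ and $\col S'=\col S$. For each $I$, the relative interiors of the cones with $\col S=I$ partition $\mathbb{A}$.

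Consider an open simplex of the barycentric subdivision of $Y$, given by full faces $F_1\subset\dots\subset F_k$. There, the coordinates which are maximal in their colors are those indexed by $F_1$. Hence $Y\cap\Omega_S$ is the order complex of the full faces containing $S$. It is contractible if $S\in\Lambda$ and empty otherwise.

Triangulate a large cube around $Y$ in $\mathbb{A}$ so that $Y$ and all $\Omega_S$ give subcomplexes, and let $X$ be the second derived neighborhood of $Y$. For $S\in\Lambda$ put
\[X_S=X\cap\Omega_S,\qquad M_S=\partial X\cap\Omega_S.\]
For $S\notin\Lambda$ these intersections are empty. The set $X_S$ is a regular neighborhood of $Y\cap\Omega_S$ in the manifold $\Omega_S$, with frontier $M_S$. So both are PL manifolds, and
\begin{equation}\label{eq:boundary}
\partial X_S=M_S\cup(X_S\cap\partial\Omega_S),\qquad\partial M_S=M_S\cap\partial\Omega_S.
\end{equation}
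By the uniqueness of regular neighborhoods, $X_S\cong N\times[-1,1]^6$, where $N$ is a regular neighborhood of $Y\cap\Omega_S$ in $\Omega_S\cap(\mathbb{A}_0\times\{0\})$. Thus $X_S$ is contractible. Its boundary is the double of $N\times[-1,1]^5$, which is simply connected. Hence $X_S$ is a PL ball.

The uncolored vertices of $\Gamma$ are the vertices of $\partial X$. Its faces are the sets $S\cup\lambda$, where $S\in\Lambda$ and $\lambda$ is a possibly empty simplex of $M_S$. For an uncolored vertex $v$, let $X_v$ be its dual cell in $\partial X$. Then, for $\lambda\ne\emptyset$, the set $X_{S\cup\lambda}$ is the dual cell of $\lambda$ in $M_S$ if $\lambda\in M_S$, and it is empty otherwise. This dual cell is a PL ball. Its boundary consists of the dual cells of the larger simplices of $M_S$ and, if $\lambda\in\partial M_S$, of the dual cell of $\lambda$ in $\partial M_S$. The interiors of the dual cells partition the interior of $M_S$. Together with \eqref{eq:boundary} this gives (M1)--(M3).

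The triangulation can be obtained from an arrangement of $O(\nu^2)$ hyperplanes in dimension at most $\nu+6$ by three barycentric subdivisions. So it has $\nu^{O(\nu)}$ vertices.
\end{proof}

\subsection{Fiber Products of Spheres}

\begin{defn}
Let $\Gamma$ and $W$ be complexes with the same set of colors, and fix linear orders on their vertices. The vertices of the \emph{fiber product} $\Gamma\otimes W$ are the uncolored vertices of $\Gamma$ and of $W$, and the pairs $(v,u)$ of vertices $v$ of $\Gamma$ and $u$ of $W$ with the same color. A set of these is a face if its projections to $\Gamma$ and to $W$ are faces and if its pairs of each color form a chain in the product order.
\end{defn}

For faces $F\in\Gamma$ and $J\in W$ with $\col F=\col J$, let $F_c$ and $J_c$ be the simplices of color $c$. Let $[F,J]$ be the polytope which is the join of the products $F_c\times J_c$ and of the uncolored vertices of $F$ and $J$. Its faces are the $[F',J']$ with $F'\subseteq F$ and $J'\subseteq J$. These polytopes form a polytopal complex, and $\Gamma\otimes W$ is its staircase triangulation. The link of an uncolored vertex in $\Gamma\otimes W$ is obtained by taking its link in the factor to which it belongs.

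\begin{prop}\label{prop:fiber}
If $\Gamma$ has a model and $W$ is a PL sphere, then $\Gamma\otimes W$ is a PL sphere. Its facets project onto facets of $W$, and adjacent facets project onto equal or adjacent facets.
\end{prop}

\begin{proof}
Let $Q=Q_\emptyset$ be the cone over $W$, and for $\emptyset\ne J\in W$ let $Q_J\subseteq\partial Q$ be the dual cell of $J$. Consider the PL balls
\[X_F\times Q_J,\qquad F\in\Gamma,\quad J\in W,\quad\col F=\col J.\]
Given $(x,q)\in X\times Q$, the point $q$ is interior to a unique $Q_J$, and by (M3) the point $x$ is then interior to a unique $X_F$ with $\col F=\col J$. So the interiors of these balls partition $X\times Q$. By Remark~\ref{rem:model}, the ball of $(F,J)$ is the union of the interiors of the balls of all $(F',J')$ with $F'\supseteq F$ and $J'\supseteq J$.

Omitting the pair $(\emptyset,\emptyset)$, we get a regular cell decomposition of the PL sphere $\partial(X\times Q)$. Its face poset is opposite to that of the polytopes $[F,J]$. Opposite posets have the same order complex, so $\Gamma\otimes W$ is a PL sphere.

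A maximal polytope $[F,J]$ corresponds to a point $X_F\times Q_J$, so $J$ is a facet. A full-dimensional simplex in $[F,J]$ projects onto all of $J$. Removing one of its vertices removes at most one vertex from the projection.
\end{proof}

\section{Spheres of Superpolynomial Diameter}\label{sec:spheres}

Let $\Sigma$ be a PL sphere with two distinguished vertices $p_0$ and $p_1$, its \emph{poles}. A \emph{crossing} is a sequence of facets, consecutive ones equal or adjacent, from a facet containing one pole to a facet containing the other. The \emph{width} of $\Sigma$ is the least number of terms without a pole in a crossing. It is a lower bound for the diameter, similar to the width of a prismatoid \cite{CriadoSantos,Santos12}. If the width is positive, the poles do not span an edge.

In the following construction a path has to run back and forth through $\Sigma$, as it does in the product construction of Santos \cite{Santos13} for pure complexes.

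\begin{prop}\label{prop:amplify}
Let $\Lambda$ be as in Proposition~\ref{prop:colored}, with $a$ vertices of the colors $1,\dots,w$. Let $\Gamma$ be obtained from it by Proposition~\ref{prop:thicken}, with $b$ uncolored vertices. Then a PL sphere $\Sigma$ with $n>2$ vertices and width $\ell\ge1$ yields a PL sphere with at most $an+b$ vertices and width at least $D\ell$.
\end{prop}

\begin{proof}
Replace each vertex of $\Sigma$ other than the poles by $w$ copies, colored $1,\dots,w$. The poles remain uncolored. For a set $J$ of new vertices, let $\pi(J)$ consist of the poles in $J$ and of the vertices of $\Sigma$ all of whose copies lie in $J$. The complex
\[W=\{J:\pi(J)\in\Sigma\}\]
is the wreath product $\partial\Delta_{w-1}\wr\Sigma$ of \cite{JoswigLutz}, except that the poles are not multiplied. It arises by one-point suspensions, so it is a PL sphere. The map $\pi$ sends facets to facets, and adjacent facets to equal or adjacent ones. By Proposition~\ref{prop:fiber}, the fiber product of any complex with a model and $W$ therefore has width at least $\ell$.

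\emph{The pieces.} Read the indices of the poles modulo $2$, and let $W_r=\link_W(p_r)$. Using the same vertex orders throughout, define
\begin{align*}
A_r&=\link_\Gamma(e_r)\otimes W&&(1\le r\le D),&&\text{with entrance $p_{r-1}$ and exit $p_r$},\\
B_r&=\link_\Gamma(\theta_r)\otimes W_r&&(1\le r<D),&&\text{with entrance $\theta_{r-1}$ and exit $\theta_{r+1}$}.
\end{align*}
These are PL spheres by Remark~\ref{rem:model} and Proposition~\ref{prop:fiber}. Entrance and exit never span an edge. In the sequence $A_1,B_1,A_2,\dots,A_D$, the link of each exit equals the link of the next entrance. For $A_r,B_r$ it is $\link_\Gamma(e_r)\otimes W_r$, and for $B_r,A_{r+1}$ it is $\link_\Gamma(e_{r+1})\otimes W_r$. We regard the entrances and exits of different pieces as distinct vertices. All other vertices come from one common set with at most $a(n-2)+b$ elements.

\emph{Convexity.} Let $A_r^\circ$ and $B_r^\circ$ arise by deleting entrance and exit. Let $\varphi$ be a face of one of these complexes, with projections $F\in\Gamma$ and $J\in W$. Then
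\[\varphi\in A_r^\circ\iff F\cup e_r\in\Gamma,\qquad\varphi\in B_r^\circ\iff F+\theta_r\in\Gamma\ \text{ and }\ J\in W_r.\]
So consecutive members of $A_1^\circ,B_1^\circ,\dots,A_D^\circ$ intersect precisely in the common links above. We claim that this sequence is convex.

The ball $X_F$ is covered by the closed sets $X_{F+\theta_r}$. The nerve of this cover is connected. Thus the vertices and edges of the path (C1) which form a face together with $F$ make up a subpath. If $\pi(J)=\emptyset$, then $J\in W_0\cap W_1$, and the members which contain $\varphi$ are consecutive. If $\pi(J)\ne\emptyset$, then $F$ has all the colors $1,\dots,w$, and by (C4) the subpath has at most one edge. If it has none, then $\varphi$ lies in only one member. If it has the edge $e_r$, then $\varphi$ lies in $A_r^\circ$ and otherwise at most in $B_{r-1}^\circ$ and $B_r^\circ$. This proves the claim.

\emph{Gluing.} Start with $A_1$ and add the pieces in order. In each step delete the current exit from the sphere built so far, and delete the entrance from the next piece. This leaves two PL balls with the same boundary. By convexity they intersect only in this boundary, so their union is a PL sphere. The link of the new exit is unchanged. We end with a PL sphere $\Sigma'$ with at most $an+b$ vertices. Its poles are the entrance of $A_1$ and the exit of $A_D$.

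\emph{The width.} Consider a crossing of $\Sigma'$ starting at the first pole, and fix $r$. Each facet of $\Sigma'$ contains a pole or lies in exactly one member of the convex sequence. So it lies before, in, or after $A_r^\circ$. Take the last term of the crossing which lies before $A_r^\circ$, and the first subsequent term which lies after $A_r^\circ$. All terms in between lie in $A_r^\circ$.

By convexity, the ridge through which the crossing leaves the former term lies in the link of the entrance of $A_r$. Likewise, the ridge through which it enters the latter term lies in the link of the exit. Replace the two terms by the cones over these ridges with the entrance and the exit as apices. This gives a crossing of $A_r$, so at least $\ell$ terms lie in $A_r^\circ$. Summing over $r$ shows that the width of $\Sigma'$ is at least $D\ell$.
\end{proof}

The number $b$ is huge, but it does not depend on $\Sigma$. It becomes negligible under iteration.

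\begin{thm}\label{thm:main}
There is a constant $c>0$ such that for every sufficiently large $n$ there is a PL sphere with $n$ vertices and diameter at least $n^{c\log\log\log n}$.
\end{thm}

\begin{proof}
Let $\kappa$ be large. Take the layering of Corollary~\ref{cor:contr}, and shorten it to length $2D$ with $D=T^{\kappa-1}$. Form $\Lambda$ and $\Gamma$. Since $\kappa\le\log_2T$, property (C2) gives $a\le T^{16}$. So $\Lambda$ has at most $T^\kappa$ vertices, and there is an absolute constant $\gamma$ with
\[\log T\le e^{\gamma\kappa},\qquad b+6\le\exp(\exp(\exp(\gamma\kappa))).\]
A hexagon with opposite poles has width $1$. Applying Proposition~\ref{prop:amplify} $k$ times yields a PL sphere with at most $(b+6)a^k$ vertices and width at least $D^k$.

Given a large $n$, choose
\[\kappa=\Bigl\lfloor\frac{\log\log\log\sqrt n}{\gamma}\Bigr\rfloor,\qquad k=\Bigl\lfloor\frac{\log n}{32\log T}\Bigr\rfloor.\]
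Then $b+6\le\sqrt n$ and $a^k\le\sqrt n$, so the sphere has at most $n$ vertices. As $\log T\le\log\log n$, we have $k\ge\log n/(64\log T)$. The width is therefore at least
\[T^{(\kappa-1)k}\ge n^{(\kappa-1)/64}.\]
A one-point suspension at a vertex other than the poles adds one vertex and does not decrease the width. So we can reach exactly $n$ vertices.
\end{proof}

\begin{cor}
No polynomial in $n$ and $d$ bounds the diameter of all PL $(d-1)$-spheres with $n$ vertices. In particular, the bound $d(n-1)$ which would follow from H\"ahnle's conjecture fails for spheres.
\end{cor}

\begin{rem}
We have not tried to optimize the exponent, and we do not know whether spheres of superpolynomial diameter can be shellable or polytopal. The ball $X$ of Proposition~\ref{prop:thicken} is a thin neighborhood of a non-convex set, and our construction provides no convex realization.
\end{rem}

\end{document}
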